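\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[a4paper,width=15cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H^{N-1}}
\newcommand{\PP}{\mathcal P_m}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{OP}[Theorem]{Open Problem}

\begin{document}

\title[Unique continuation from sets of codimension one]{Unique continuation from sets of codimension one for fractional Schr\"odinger equations of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of $(-\Delta)^su=Vu$, with $N\ge2$, $0<s<N/2$ and $V\in L^{N/2s}_{\rm loc}$, is trivial if its zeros in a compact set have infinite $(N-1)$-dimensional Hausdorff measure. Neither the size of the set nor the exponent $N/2s$ can be lowered. The zero set of a nontrivial solution is rectifiable, and its upper density at each point is at most the vanishing order. Its measure is bounded in terms of a doubling index. For noninteger $s$ this bound cannot be linear, even for smooth and arbitrarily small potentials. The upper bounds rest on approximating the solution, around each zero, by one polynomial at all scales.
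\end{abstract}

\maketitle

\section{Introduction and main results}

We consider the fractional Schr\"odinger equation
\begin{equation}\label{eq:main}
(-\Delta)^su=Vu\qquad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^N$ is open and connected, $(-\Delta)^s$ is the Fourier multiplier $|\xi|^{2s}$, and
\begin{equation}\label{eq:hyp}
N\ge2,\qquad 0<s<\tfrac N2,\qquad V\in L^{N/2s}_{\rm loc}(\Omega).
\end{equation}
The exponent $N/2s$ is the scaling critical one. Our aim is to determine how large a set of zeros must be in order to force a solution to be trivial.

Felli and Ferrero \cite{FF} treated the case $1<s<2$, $V=0$. They proved that a solution $u\in\mathcal D^{s,2}(\R^N)$ with $(-\Delta)^su\in(\mathcal D^{s-1,2}(\R^N))^\star$ is trivial if it vanishes to infinite order at a point, or on a set of positive Lebesgue measure \cite[Theorems 1.1 and 1.2]{FF}. For $0<s<1$, principles of these two kinds in the presence of potentials are due to Fall and Felli \cite{FaFe}, R\"uland \cite{R1}, and Ghosh, R\"uland, Salo and Uhlmann \cite{GRSU}. Garc\'ia-Ferrero and R\"uland \cite{GR} extended them to higher orders, with Hardy type potentials in the first principle and bounded potentials in the second. For critical potentials, Seo \cite{Seo} deduced unique continuation from open sets from the Carleman inequality of Jerison, Kenig and Stein \cite{JK,St}. Recently Prasad \cite{Pr} used the same inequality to prove strong unique continuation for $0<s<1$ and $N\ge3$.

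For second order local equations much more is known, since nodal sets have locally finite $\HH$ measure. Hardt and Simon \cite{HS} bounded this measure in small balls by a multiple of the vanishing order. At unit scale, the bound is linear in the doubling index for analytic coefficients \cite{DF,Lin} and polynomial for smooth ones \cite{Lo}. A linear bound fails for smooth metrics in dimensions three and four \cite{OA}. The fractional counterparts closest to our subject are the estimate of R\"uland \cite{R2} for eigenfunctions with analytic data, and the linear bound of Sire, Terracini and Tortone \cite{STT} for $V=0$ and $0<s<1$. Both use analyticity. In the nonlocal case every homogeneous polynomial can occur as a blow-up, so degenerate zeros may fill a hypersurface. Moreover, under \eqref{eq:hyp} solutions need not be continuous.

We now fix the notion of solution. Let $q=\frac{2N}{N-2s}$ and $\|u\|_*=\int_{\R^N}|u|(1+|x|)^{-N-2s}dx$. A \emph{solution} of \eqref{eq:main} is a function $u$ with $\|u\|_*<\infty$ and $u\in L^q_{\rm loc}(\Omega)$ such that
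\[
\int_{\R^N}u\,(-\Delta)^s\phi\,dx=\int_\Omega Vu\,\phi\,dx\qquad\text{for all }\phi\in C_c^\infty(\Omega).
\]
By the Sobolev embedding, this includes weak solutions in $\mathcal D^{s,2}(\R^N)$ or $H^s(\R^N)$. Both $u$ and $V$ may be complex valued, so the inequality $|(-\Delta)^su|\le|Vu|$ is also covered. The \emph{zero set} of $u$ is
\[
Z(u)=\Big\{x\in\Omega:\lim_{r\to0}\fint_{B_r(x)}|u|=0\Big\}.
\]
It is the usual zero set if $u$ is continuous, and it always contains almost every point of $\{u=0\}\cap\Omega$.

Our first result replaces sets of positive Lebesgue measure by sets of codimension one.

\begin{Theorem}\label{t:uc}
Assume \eqref{eq:hyp} and let $u$ be a solution of \eqref{eq:main}. If $\HH(Z(u)\cap E)=\infty$ for some compact set $E\subset\Omega$, then $u\equiv0$ in $\Omega$. In particular, $u\equiv0$ in $\Omega$ if $Z(u)$ has Hausdorff dimension larger than $N-1$.
\end{Theorem}

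No finite amount of measure is enough, as the solutions $\cos(kx_1)$ show. Theorem \ref{t:uc} follows from a description of the zero set, which involves the set
\[
\Sigma=\Big\{x\in\Omega:\int_0\|V\|_{L^{N/2s}(B_r(x))}\frac{dr}r=\infty\Big\}.
\]
This set is empty if $V\in L^t_{\rm loc}(\Omega)$ for some $t>N/2s$. In general it has Hausdorff dimension zero. Indeed, if $x\in\Sigma$ and $\alpha>0$, then $\int_{B_r(x)}|V|^{N/2s}>r^\alpha$ for arbitrarily small $r$, and by Vitali's lemma such points form a set of dimension at most $\alpha$.

\begin{Theorem}\label{t:struct}
Assume \eqref{eq:hyp} and let $u$ be a solution of \eqref{eq:main} with $u\not\equiv0$ in $\Omega$.
\begin{itemize}
\item[(i)] The set $Z(u)\setminus\Sigma$ lies in countably many Lipschitz graphs of dimension $N-1$. For every compact $E\subset\Omega$, the $r$-neighborhood of $E\cap Z(u)\setminus\Sigma$ has volume $O(r)$ as $r\to0$.
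\item[(ii)] At every $x\in\Omega$ the vanishing order $k(x)=\lim_{r\to0}\big(\log\fint_{B_r(x)}|u|\big)/\log r$ exists and is a nonnegative integer. If $\omega_{N-1}$ is the volume of the unit ball of $\R^{N-1}$, then
\begin{equation}\label{eq:density}
\limsup_{r\to0}\frac{\HH(Z(u)\cap B_r(x))}{\omega_{N-1}r^{N-1}}\le k(x).
\end{equation}
\end{itemize}
\end{Theorem}

Equality holds in \eqref{eq:density} at the origin for $V=1$ and $u=J_k(\rho)\cos k\vartheta$, where $x_1+ix_2=\rho e^{i\vartheta}$ and $J_k$ is the Bessel function. The assumption on $V$ is also optimal among Lebesgue spaces.

\begin{Theorem}\label{t:sub}
Let $N\ge2$, $0<s<N/2$ and $1\le t<N/2s$. There are real functions $V\in L^t(\R^N)$ and $u\in\mathcal D^{s,2}(\R^N)\cap C(\R^N)$, with $Vu$ continuous, such that $(-\Delta)^su=Vu$ in $\R^N$, $u\not\equiv0$ and $\HH(Z(u)\cap B_1)=\infty$.
\end{Theorem}

We next ask for bounds at unit scale. For a solution in $B_{64}$ with $u\in L^q(B_{64})$ and $u\not\equiv0$ in $B_1$, we define the doubling index
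\[
\Lambda=\Lambda(u)=2+\log\frac{\|u\|_{L^q(B_{64})}+\|u\|_*}{\|u\|_{L^q(B_1)}}.
\]

\begin{Theorem}\label{t:unif}
Let $N\ge2$ and $0<s<N/2$. There are $\e_0,C>0$, depending only on $N$ and $s$, with the following property. If $u$ is as above and $\|V\|_{L^{N/2s}(B_{64})}\le\e_0$, then for $0<r\le1$ the $r$-neighborhood of $B_1\cap Z(u)\setminus\Sigma$ has volume at most $\Lambda^{C\Lambda}r$, and
\[
\HH(Z(u)\cap B_1)\le\Lambda^{C\Lambda}.
\]
\end{Theorem}

The smallness of $V$ always holds after rescaling a small ball. In view of \eqref{eq:density} and of \cite{STT}, one would expect the optimal bound to be $C\Lambda$. This is false, already in the plane.

\begin{Theorem}\label{t:nolin}
Let $N\ge2$, $0<s<N/2$ and $s\notin\N$. There are real potentials $V_n\to0$ in $C^\infty(\overline{B_{64}})$ and real solutions $u_n\in C^\infty(\R^N)\cap L^\infty(\R^N)$ of $(-\Delta)^su_n=V_nu_n$ in $B_{64}$ such that
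\[
\HH(Z(u_n)\cap B_1)/\Lambda(u_n)\to\infty.
\]
\end{Theorem}

We have not closed the gap between the last two theorems.

\begin{OP}
Decide whether $\Lambda^{C\Lambda}$ can be replaced by $\Lambda^C$ in Theorem \ref{t:unif}.
\end{OP}

\begin{remark}
Theorem \ref{t:struct}(ii) contains the strong unique continuation principle. Our results also apply to $(-\Delta)^su=hu+f(x,u)$ with $h\in L^{N/2s}_{\rm loc}$ and $|f(x,u)|\le C(|u|+|u|^{q-1})$, by taking $V=h+f(x,u)/u$ on $\{u\ne0\}$ and $V=0$ elsewhere. Hence both principles asked for in \cite[Open Problem 1.3]{FF} hold. If $u$ and $V$ are locally bounded, then Theorem \ref{t:uc} is true for all $N\ge1$ and $s>0$: one adds dummy variables and uses the volume estimate in Theorem \ref{t:struct}(i).
\end{remark}

We do not use the Caffarelli--Silvestre extension. As in \cite{Seo,Pr}, we subtract Taylor polynomials from the Riesz kernel and apply the inequality of \cite{JK,St}. Here this serves to show that $u$ is close, in every small ball, to a polynomial of degree at most $C\Lambda$. The main step is that, if the errors are summable over the dyadic scales around a point, then one polynomial approximates $u$ at all these scales. Consequently a thin cone with vertex at that point meets the zero set at a bounded number of scales only, and this limits the number of zeros on a line. The points where the errors are not summable are controlled by the finite measure $|V|^{N/2s}dx$.

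The role of effective uniqueness of blow-ups in volume estimates was shown by Naber and Valtorta \cite{NV} for local equations; see also \cite{HJ}. Counting the scales at which a cone meets a set is an idea used by Martikainen and Orponen \cite{MO}. Theorem \ref{t:sub} uses concentrated potentials, in the spirit of \cite{KN,KT}. Theorem \ref{t:nolin} shares with \cite{OA} the principle that a steep amplitude permits fast oscillation in an orthogonal direction. In our case the metric is flat, and the amplitude is supplied by the nonlocality of the operator.

Section \ref{s:prel} collects notation and auxiliary inequalities. In Section \ref{s:int} we rewrite \eqref{eq:main} in integral form. Section \ref{s:approx} contains the approximation by polynomials, and Section \ref{s:count} the counting argument and a blow-up analysis. The theorems are proved in Section \ref{s:proofs}. The Carleman inequality and an approximation lemma are proved in the Appendix.

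\section{Preliminaries and notations}\label{s:prel}

\noindent{\bf Notations.}
\begin{itemize}
\item Unless otherwise stated, $C$ and $c$ are positive constants depending only on $N$ and $s$.
\item $r_j=2^{-j}$, $r_\infty=0$, and $\|g\|_{x,r}=\big(\fint_{B_r(x)}|g|^q\big)^{1/q}$.
\item $p=\frac{2N}{N+2s}$ is the exponent conjugate to $q$. Thus $\|Vu\|_p\le\|V\|_{N/2s}\|u\|_q$.
\item $\Phi(x)=c_{N,s}|x|^{2s-N}$ is the fundamental solution of $(-\Delta)^s$, and $If=\Phi*f$. The Hardy--Littlewood--Sobolev inequality gives $\|If\|_q\le C\|f\|_p$.
\item $\PP$ is the space of complex polynomials of degree less than $m$. For $P=\sum c_\alpha y^\alpha\in\PP$, we write $P_k$ for its homogeneous part of degree $k$, and $|P|_r=\sum|c_\alpha|r^{|\alpha|}$. On $B_r$ we have $|P|\le|P|_r$ and $|\nabla P|\le m|P|_r/r$.
\item $x^*=x/|x|^2$.
\end{itemize}

\medskip
The identity $|x^*-y^*|=|x-y|/(|x||y|)$ gives the Kelvin formula
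\begin{equation}\label{eq:kelvin}
|x|^{2s-N}(Ig)(x^*)=I\big(|y|^{-N-2s}g(y^*)\big)(x).
\end{equation}
For $y\ne0$ let $\Pi_y\in\PP$ be the Taylor polynomial of $\Phi(\cdot-y)$ at the origin. The function $\Phi(z-y)$ extends holomorphically to $\{z\in\C^N:|z|\le|y|/4\}$, with modulus at most $C|y|^{2s-N}$. Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|\Pi_y|_{2|y|}\le C^m|y|^{2s-N},\qquad
|\Phi(x-y)-\Pi_y(x)|\le C^m|x|^m|y|^{2s-N-m}\quad\text{if }|x|\le\tfrac{|y|}8.
\end{equation}
For $f\in L^p$ with compact support in $\R^N\setminus\{0\}$ we set $T_mf(x)=\int(\Phi(x-y)-\Pi_y(x))f(y)\,dy$. The following inequality is essentially that of \cite{JK,St}; see also \cite{Seo,Pr}. A proof covering our whole range of $N$ and $s$ is given in Section \ref{ss:carl}.

\begin{Proposition}\label{p:carl}
There is $\kappa=\kappa(N,s)\in(0,1)$ such that, for every integer $m\ge1$ and $\tau=m-\kappa+N/q$,
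\[
\big\||x|^{-\tau}T_mf\big\|_q\le C\big\||x|^{-\tau}f\big\|_p .
\]
\end{Proposition}

We shall also use the Remez inequality of Brudnyi and Ganzburg \cite{BG}: for $P\in\PP$ and measurable $E\subset B_1$ with $|E|>0$,
\begin{equation}\label{eq:remez}
\sup_{B_1}|P|\le\big(4N|B_1|/|E|\big)^m\sup_E|P| .
\end{equation}
We call a set of the form $\bigcup_i(\alpha_i/2,2\alpha_i)$, with at most $m$ numbers $\alpha_i>0$, an \emph{$m$-set}.

\begin{Lemma}\label{l:poly}
Let $m\ge2$. There are $K\in[1,m^{Cm}]$ and a set $\mathcal E$ of at most $m^{Cm}$ unit vectors such that, for every nonzero $P\in\PP$:
\begin{itemize}
\item[(i)] $|P|_r\le K\fint_{B_r}|P|$ for all $r>0$;
\item[(ii)] there are $e\in\mathcal E$ and an $m$-set $A$ such that $|P|_{|t|}\le K|P(te)|$ for all real $t\neq0$ with $|t|\notin A$.
\end{itemize}
\end{Lemma}

\begin{proof}
Iterating Markov's inequality gives $|P|_1\le m^{Cm}\sup_{B_1}|P|$. Then (i) follows from \eqref{eq:remez} with $E=\{|P|\le2\fint_{B_1}|P|\}$ and scaling.

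By \eqref{eq:remez}, for each $k<m$ the subset of $B_1$ where $|P_k|<(8Nm)^{-m}\sup_{B_1}|P_k|$ has measure at most $|B_1|/2m$. By homogeneity there is thus a unit vector $e'$ with $|P_k(e')|\ge2\gamma|P_k|_1$ for all $k$, where $\gamma=m^{-Cm}$. Let $\mathcal E$ be a maximal $\gamma/m$-separated subset of the sphere. Then $|P_k(e)|\ge\gamma|P_k|_1$ for all $k$ and some $e\in\mathcal E$. Write $P(te)=b\prod(t-t_i)$ and take the nonzero $|t_i|$ as the $\alpha_i$. For $|t|\notin A$ we get
\[
\gamma|P|_{|t|}\le\sum_k|P_k(e)||t|^k\le|b|\prod(|t|+|t_i|)\le3^m|P(te)|.\qedhere
\]
\end{proof}

\begin{Lemma}\label{l:comb}
Let $T\subset\R$ be finite. Suppose that for each $t\in T$ the distances from $t$ to the other points of $T$ lie in an $m$-set, which may depend on $t$. Then $\#T\le9^m$.
\end{Lemma}

\begin{proof}
The case $m=0$ is clear. Let $d>0$ be the diameter of $T$, and split $T$ into nine parts of diameter at most $d/9$. Every $t\in T$ is at distance at least $d/2$ from some point of $T$. An interval $(\alpha/2,2\alpha)$ containing this distance lies above $d/8$. Hence each part satisfies the assumption with $m-1$, and we conclude by induction.
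\end{proof}

\section{An integral formulation of equation \eqref{eq:main}}\label{s:int}

Fix $\zeta\in C_c^\infty(B_{64})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{32}$.

\begin{Lemma}\label{l:int}
Let $u$ solve \eqref{eq:main} in $B_{64}$ and let $f=\zeta Vu$. Then $u=If+h$ a.e.\ in $B_8$, where $h$ is holomorphic in $\{z\in\C^N:|z|<8\}$ and $|h|\le C\|u\|_*$ there.
\end{Lemma}

\begin{proof}
For $|z|<8$ put
\[
g_z(y)=c_{N,s}\,(1-\zeta(y^*))\big(1-2z\cdot y+(z\cdot z)|y|^2\big)^{(2s-N)/2}.
\]
These functions are supported in $\overline{B_{1/32}}$, holomorphic in $z$, and smooth in $y$ with bounds uniform in $z$. Hence $|(-\Delta)^sg_z(y)|\le C(1+|y|)^{-N-2s}$, and the same bound holds for
\[
\Psi(z,y)=|y|^{-N-2s}\big((-\Delta)^sg_z\big)(y^*).
\]
For real $x\in B_8$, formula \eqref{eq:kelvin} gives $I\Psi(x,\cdot)=(1-\zeta)\Phi(x-\cdot)$.

Let $\phi\in C_c^\infty(B_8)$ and $\psi=\int\phi(x)\Psi(x,\cdot)\,dx$. Then $\zeta I\phi=I(\phi-\psi)$, so $(-\Delta)^s(\zeta I\phi)=\phi-\psi$. Testing the equation with $\zeta I\phi$ we find $\int u\phi-\int u\psi=\int\phi\,If$. This is the claim, with $h(z)=\int\Psi(z,y)u(y)\,dy$.
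\end{proof}

\section{Approximation by polynomials at all scales}\label{s:approx}

In this section and the next, $u$ and $V$ are as in Theorem \ref{t:unif}, with $\e_0\le1$, and we normalize $\|u\|_{L^q(B_{64})}+\|u\|_*=1$. Thus $\|f\|_p\le1$ and $\|u\|_{L^q(B_1)}\ge e^{-\Lambda}$. We let $m=\lceil C_0\Lambda\rceil$. The constants $\e_0$ and $C_0\ge1$ are fixed in the next proof. We write
\[
Z^*=B_1\cap Z(u)\setminus\Sigma,\qquad v_j(x)=\|V\|_{L^{N/2s}(B_{r_j}(x))}.
\]
For $x\in B_1$ and $j\ge0$, let $P^j=P^j_x\in\PP$ be the Taylor polynomial at $y=0$ of
\[
y\mapsto\big(h+I(f\one_{\R^N\setminus B_{r_j}(x)})\big)(x+y),
\]
and let $a_j=|P^j|_{r_j}$.

\begin{Proposition}\label{p:approx}
There is $C_1=C_1(N,s)$ such that, with
\[
\e_j=\e_j(x)=C_1^m\Big(r_j^\kappa+\sum_{i=0}^j2^{-\kappa(j-i)}v_i(x)\Big),
\]
we have $a_j>0$ and
\begin{equation}\label{eq:approx}
\|u-P^j(\cdot-x)\|_{x,r_j}\le\e_ja_j,\qquad|P^{j+1}-P^j|_{r_j}\le\e_ja_j
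\end{equation}
for all $x\in B_1$ and $j\ge0$.
\end{Proposition}

\begin{proof}
We translate $x$ to the origin. Let $\tilde h$ be $h$ minus its Taylor polynomial in $\PP$, so that $|\tilde h(y)|\le C(|y|/7)^m$ on $B_4$. By Lemma \ref{l:int},
\begin{equation}\label{eq:split}
u-P^j=I(f\one_{B_{r_j}})+T_m(f\one_{\R^N\setminus B_{r_j}})+\tilde h\qquad\text{in }B_4 .
\end{equation}

{\bf Step 1.} Let $w(y)=\max\{|y|,r_j\}^{-\tau}$ and $X=\|wu\|_{L^q(B_4)}<\infty$. We prove that
\begin{equation}\label{eq:X}
4^{-m}\le X\le Cr_j^{\kappa-m}a_j .
\end{equation}
Since $\tau-(m-1)=1-\kappa+N/q$, we have $\|wP^j\|_q\le Cr_j^{\kappa-m}a_j$. Also $\|w\tilde h\|_{L^q(B_4)}\le C4^{-m}$. By the Hardy--Littlewood--Sobolev inequality and Proposition \ref{p:carl}, the other two terms of \eqref{eq:split}, multiplied by $w$, have $L^q$ norm at most $C\|wf\|_p\le C\e_0X+C4^{-m}$. Therefore, with some $C\ge1$,
\[
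X\le Cr_j^{\kappa-m}a_j+C\e_0X+C4^{-m}.
\]
The original unit ball is now contained in $B_2$, so $X\ge c\,2^{-m}e^{-\Lambda}$. We fix $\e_0$ and $C_0$ so that $C\e_0\le\frac14$ and $C4^{-m}\le X/4$. This gives \eqref{eq:X}.

{\bf Step 2.} By H\"older's inequality,
\begin{equation}\label{eq:f}
r_i^{-N/q}\|f\|_{L^p(B_{r_i})}\le v_i\,r_i^{m-\kappa}X\qquad\text{for }0\le i\le j.
\end{equation}
Moreover, if $g$ vanishes in $B_R$ and $\rho\le R$, then
\[
\|T_mg\|_{0,\rho}\le C^m(\rho/R)^mR^{-N/q}\|g\|_p .
\]
This follows from \eqref{eq:cauchy} and H\"older's inequality if $\rho\le R/8$, and from Proposition \ref{p:carl} otherwise. We apply it to the restrictions of $f$ to $\R^N\setminus B_1$ and to $B_{r_i}\setminus B_{r_{i+1}}$, $0\le i<j$. The first term on the right of \eqref{eq:split} is estimated by the Hardy--Littlewood--Sobolev inequality. Using \eqref{eq:f} we obtain
\[
\|u-P^j\|_{0,r_j}\le C^mr_j^m\Big(1+X\sum_{i=0}^jv_ir_i^{-\kappa}\Big).
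\]
Together with \eqref{eq:X}, this is the first inequality in \eqref{eq:approx}.

Finally, $P^{j+1}-P^j=\int_{B_{r_j}\setminus B_{r_{j+1}}}\Pi_yf(y)\,dy$. By \eqref{eq:cauchy}, \eqref{eq:f} and \eqref{eq:X},
\[
|P^{j+1}-P^j|_{r_j}\le C^mr_j^{-N/q}\|f\|_{L^p(B_{r_j})}\le C^mv_ja_j.\qedhere
\]
\end{proof}

By absolute continuity of the integral, $\e_j\to0$ uniformly in $B_1$. Moreover $\sum_j\e_j(x)<\infty$ if $x\notin\Sigma$. From now on the equation is used only through \eqref{eq:approx}.

\begin{Lemma}\label{l:order}
For every $x\in B_1$ the vanishing order $k=k(x)$ exists and is an integer with $0\le k<m$. Every sequence $\lambda_n\to0^+$ has a subsequence along which $u(x+\lambda_n\cdot)/\|u\|_{x,\lambda_n}$ converges in $L^q(B_2)$ to a nonzero homogeneous polynomial of degree $k$.
\end{Lemma}

\begin{proof}
For $0\le k<m$ let $w_j=a_j^{-1}\sum_{d>k}|P^j_d|_{r_j}\in[0,1]$. By \eqref{eq:approx},
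\[
\sum_{d>k}|P_d^{j+1}|_{r_{j+1}}\le2^{-k-1}(w_j+\e_j)a_j,\qquad
\sum_{d\le k}|P_d^{j+1}|_{r_{j+1}}\ge2^{-k}(1-w_j-\e_j)a_j .
\]
Hence, with $F(w)=w/(2-w)$,
\begin{equation}\label{eq:F}
w_{j+1}\le F(w_j+\e_j)\qquad\text{whenever }w_j+\e_j<1 .
\end{equation}
Since $F(w)<w$ on $(0,1)$ and $\e_j\to0$, either $w_j\to1$ or $w_j\to0$. The second case occurs for $k=m-1$. For the least $k$ for which it occurs we have $|P^j-P^j_k|_{r_j}=o(a_j)$, and so $a_{j+1}/a_j\to2^{-k}$. Both claims now follow from \eqref{eq:approx} and Lemma \ref{l:poly}(i).
\end{proof}

Near a zero, $u$ cannot be close to a nonzero constant.

\begin{Lemma}\label{l:nondeg}
Let $y\in Z^*$, and suppose that $\e_j(y)\le\frac1{10K}$ for all $j\ge i$. Then $|b|\le17K\|u-b\|_{y,r_i}$ for every $b\in\C$.
\end{Lemma}

\begin{proof}
Take $w_j$ as above, at the point $y$ and with $k=0$. Suppose that $w_i\le\frac14$. By \eqref{eq:F}, $w_j\le\frac14$ for all $j\ge i$, and then $|P_0^{j+1}|\ge(1-2\e_j)|P_0^j|$. Since $y\notin\Sigma$, this gives $\inf_ja_j>0$. But $\fint_{B_{r_j}(y)}|u|\ge(\frac34-\frac14-\frac1{10})a_j$, which contradicts $y\in Z(u)$.

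Thus $w_i>\frac14$, and by Lemma \ref{l:poly}(i)
\[
\|u-b\|_{y,r_i}\ge K^{-1}|P^i-b|_{r_i}-\e_ia_i\ge\frac{a_i}{8K}.
\]
As $|b|\le\|u\|_{y,r_i}+\|u-b\|_{y,r_i}$ and $\|u\|_{y,r_i}\le2a_i$, the claim follows.
\end{proof}

The next lemma replaces the sequence $P^j$ by a single polynomial.

\begin{Lemma}\label{l:shadow}
Let $x\in B_1$ and $0\le j_0\le j_1\le\infty$, and suppose that $\sum_{j=j_0}^{j_1}\e_j(x)\le\delta\le\frac1{8m}$. Then there is a nonzero $P\in\PP$ such that
\[
\|u-P(\cdot-x)\|_{x,r_j}\le10m\delta\,|P|_{r_j}\qquad\text{for all integers }j\in[j_0,j_1].
\]
\end{Lemma}

\begin{proof}
Assume first that $j_1<\infty$. Fix $k<m$ and put $b_j=a_jr_j^{-k}$. Let $j_0\le i\le j\le l\le j_1$. We compare the parts of high degree with the larger scale, and those of low degree with the smaller one:
\begin{align*}
|P^j_d|_1r_j^{d-k}&\le|P^i_d|_1r_i^{d-k}+\sum_{i\le t<j}|P_d^{t+1}-P_d^t|_1r_t^{d-k}&&\text{if }d\ge k,\\
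|P^j_d|_1r_j^{d-k}&\le|P^l_d|_1r_l^{d-k}+\sum_{j\le t<l}|P_d^{t+1}-P_d^t|_1r_t^{d-k}&&\text{if }d<k.
\end{align*}
Summing over $d$ and using \eqref{eq:approx}, we get $b_j\le b_i+b_l+\delta\max_{i\le t\le l}b_t$. Hence
\begin{equation}\label{eq:qc}
\max_{i\le t\le l}b_t\le2(b_i+b_l).
\end{equation}
Let $j(k)$ minimize $b_j$ on $[j_0,j_1]$, and set $P_k=P_k^{j(k)}$. By \eqref{eq:qc}, $b_t\le4b_j$ for all $t$ between $j$ and $j(k)$. Since $|P_k^{t+1}-P_k^t|_1\le\e_tb_t$, we obtain $|P_k-P_k^j|_1\le4\delta b_j$. Therefore $P=\sum_kP_k$ satisfies
\begin{equation}\label{eq:sh}
|P-P^j|_{r_j}\le4m\delta\,a_j\qquad\text{for }j_0\le j\le j_1 .
\end{equation}
The case $j=j_0$ bounds $P$ independently of $j_1$. By compactness, \eqref{eq:sh} can therefore be achieved for $j_1=\infty$ too. It implies $a_j\le2|P|_{r_j}$, and we conclude by \eqref{eq:approx}.
\end{proof}

\section{Counting zeros and a blow-up analysis}\label{s:count}

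Let $\theta$ be the largest power of $2$ smaller than $(204\,m\,8^mK^2)^{-1}$, and let $\eta=\theta^{N+1}$. Both are at least $m^{-Cm}$. Let $\mu$ be the measure $|V|^{N/2s}dx$ on $B_{64}$. Its total mass is at most $1$.

\begin{Lemma}\label{l:cone}
Let $x\in B_1$ and $j_0\le j_1\le\infty$ satisfy $\sum_{j=j_0}^{j_1}\e_j(x)\le\eta$. There are $e\in\mathcal E$ and an $m$-set $A$ with the following property. If $y\in Z^*\setminus\{x\}$ and $t=(y-x)\cdot e$ satisfy
\[
\sup_{j\ge j_0}\e_j(y)\le\eta,\qquad r_{j_1}\le|y-x|\le r_{j_0}/2,\qquad|y-x-te|\le\theta|y-x|,
\]
then $|t|\in A$.
\end{Lemma}

\begin{proof}
Take $P$ from Lemma \ref{l:shadow}, and then $e$ and $A$ from Lemma \ref{l:poly}(ii). Choose $j\in[j_0,j_1]$ with $r_j/4<|y-x|\le r_j/2$, so that $|t|\ge r_j/8$. On the ball $B_{\theta r_j}(y)\subset B_{r_j}(x)$ we have $|P(\cdot-x)-P(te)|\le2m\theta|P|_{r_j}$. Hence
\[
\|u-P(te)\|_{y,\theta r_j}\le(10m\eta\,\theta^{-N}+2m\theta)|P|_{r_j}\le12m\theta\,8^m|P|_{|t|}.
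\]
Lemma \ref{l:nondeg} gives $|P(te)|\le204\,m\,8^mK\theta\,|P|_{|t|}<K^{-1}|P|_{|t|}$. Thus $|t|\in A$.
\end{proof}

\begin{Lemma}\label{l:rect}
The set $Z^*$ lies in countably many Lipschitz graphs of dimension $N-1$.
\end{Lemma}

\begin{proof}
Let $x\in Z^*$, and apply Lemma \ref{l:cone} with $j_0$ large and $j_1=\infty$. Since an $m$-set stays away from $0$, there are $e\in\mathcal E$ and $n\in\N$ such that
\[
|y-x-((y-x)\cdot e)e|>\theta|y-x|\qquad\text{for all }y\in Z^*\text{ with }0<|y-x|<1/n .
\]
A subset of $Z^*$ of diameter less than $1/n$, whose points share the same $e$ and $n$, lies in a Lipschitz graph over $e^\perp$.
\end{proof}

\begin{Proposition}\label{p:count}
Let $0\le i\le n$. Let $S\subset Z^*$ have diameter at most $4r_i$ and mutual distances at least $r_n$, and suppose that
\[
\mu(B_{r_j}(x))\le(r_j/r_i)^{1/2}\qquad\text{for all }x\in S\text{ and }i<j\le n .
\]
Then $\#S\le m^{Cm}(r_i/r_n)^{N-1}$.
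\end{Proposition}

\begin{proof}
Let $\kappa'=\min\{\kappa/2,s/N\}$. For $x\in S$ and every $j\ge0$ we have $v_j(x)\le2^{-\kappa'(\min\{j,n\}-i)}$, because $v_j\le1$ and $v_j$ is nonincreasing in $j$. It follows that
\[
\e_j(x)\le C^m2^{-\kappa'(\min\{j,n\}-i)}.
\]
Thus there is an integer $J\ge0$ with $2^J\le m^{Cm}$ such that, if $j_0=i+J\le n$, then
\[
\sum_{j=j_0}^n\e_j\le\eta\quad\text{and}\quad\sup_{j\ge j_0}\e_j\le\eta\qquad\text{on }S.
\]
Split $S$ into at most $C2^{NJ}$ parts of diameter at most $r_{j_0}/2$. If $j_0>n$, each part has at most one point and we are done.

Otherwise, apply Lemma \ref{l:cone} with $j_1=n$ at each point of $S$, and split each part according to the vector $e\in\mathcal E$ so obtained. Split each new part into at most $C(r_i/\theta r_n)^{N-1}$ pieces whose projections on $e^\perp$ have diameter at most $\theta r_n$. Any two distinct points $x,y$ of one piece satisfy the assumptions of Lemma \ref{l:cone}. Hence the numbers $x\cdot e$, for $x$ in the piece, are distinct and satisfy the assumption of Lemma \ref{l:comb}. Each piece therefore has at most $9^m$ points.
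\end{proof}

At infinitesimal scales, the number of zeros on a line can be bounded sharply.

\begin{Proposition}\label{p:density}
Inequality \eqref{eq:density} holds at $x=0$.
\end{Proposition}

\begin{proof}
In this proof constants may depend on $m$.

{\bf Step 1.} We discard a set of measure $o(r^{N-1})$. For small $r$ choose $l$ with $8r\le r_l<16r$, and let $\delta=\mu(B_{2r_l})^{1/2}+r$, which tends to $0$ with $r$. Let $G_r$ be the set of $x\in Z^*\cap B_r$ such that
\[
\mu(B_{r_i}(x))\le\delta\,(r_i/r_l)^{1/2}\qquad\text{for all }i\ge l.
\]
By Vitali's lemma, the points where this inequality fails for infinitely many $i$ form a set of dimension at most $1/2$. Since $\mu(B_{2r_l})\le\delta^2$, the points of $Z^*\cap B_r$ where it fails for the last time at $i$ are covered by at most $\delta(r_l/r_i)^{1/2}$ balls of radius $2r_i$. By Proposition \ref{p:count} with $n\to\infty$, those in one ball have $\HH$ measure at most $Cr_i^{N-1}$. Summing over $i\geq l$, we get
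\begin{equation}\label{eq:bad}
\HH(Z(u)\cap B_r\setminus G_r)\le C\delta r^{N-1}.
\end{equation}

{\bf Step 2.} On $G_r$ we have $\sum_{j\ge l}\e_j\le C(\e_l+\delta^{2s/N})$, which tends to $0$ uniformly as $r\to0$. By Lemma \ref{l:shadow} there is $\sigma(r)\to0$ such that each $x\in G_r$ has a nonzero $P\in\PP$ with
\begin{equation}\label{eq:adm}
P(0)=0,\qquad\|u-P(\cdot-x)\|_{x,\rho}\le\sigma(r)|P|_\rho\quad\text{for }0<\rho\le8r .
\end{equation}
The first condition follows from the second, since $x\in Z(u)$.

Fix $\gamma>0$. Call a pair $(x,e)$, with $|e|=1$, \emph{admissible} if some nonzero $P\in\PP$ satisfies \eqref{eq:adm} and $|P_d(e)|\ge\gamma|P_d|_1$ for all $d$. These pairs form a $\sigma$-compact set. By \eqref{eq:remez}, for each $x\in G_r$ the directions that are not admissible have measure at most $\beta(\gamma)$, where $\beta(\gamma)\to0$ as $\gamma\to0$.

We give the lines $L=y+\R e$, $y\in e^\perp$, the measure $dL=dy\,de$. Let $\nu_r(L)$ be the number of points $x\in G_r\cap rL$ such that $(x,e)$ is admissible, and let $c_N=\int_{|e|=1}|e_1|\,de$. By Lemma \ref{l:rect} and the area formula for the projections on $e^\perp$,
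\begin{equation}\label{eq:crofton}
(c_N-\beta(\gamma))\,\HH(G_r)\le r^{N-1}\int\nu_r(L)\,dL .
\end{equation}

{\bf Step 3.} Let $\lambda_n\to0^+$, let $L_n$ be any lines, and let $x_n^1,\dots,x_n^\nu$ be distinct points counted by $\nu_{\lambda_n}(L_n)$, with $\nu$ fixed. Let $P_{n,i}$ be the corresponding polynomials. Let $p_{n,i}$ be the restriction of $P_{n,i}(\cdot-x_n^i)$ to $\lambda_nL_n$, regarded as a polynomial in one complex variable.

Suppose that $|x_n^i-x_n^j|\le\rho_n\le4\lambda_n$. On $B_{\rho_n}(x_n^i)$, both $P_{n,i}(\cdot-x_n^i)$ and $P_{n,j}(\cdot-x_n^j)$ approximate $u$, by \eqref{eq:adm}. Since all norms on $\PP$ are equivalent, their difference is $o(|P_{n,i}|_{\rho_n})$ there. By admissibility, $|P_{n,i}|_{\rho_n}$ is comparable to the supremum of $|p_{n,i}|$ on the disc of center $x_n^i$ and radius $\rho_n$. Hence, after rescaling this disc to the unit disc and dividing by that supremum, $p_{n,i}$ and $p_{n,j}$ have the same nonzero limit along a subsequence.

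We claim that, along a subsequence, the following holds. \emph{If $A\subset\{1,\dots,\nu\}$, $i\in A$, and $\rho_n$ is the diameter of $\{x_n^j\}_{j\in A}$, then $p_{n,i}$ has at least $\#A$ roots within distance $o(\rho_n)$ of this set.} Roots are counted with multiplicity. We may assume that all ratios of mutual distances converge in $[0,\infty]$, and we use induction on $\#A$.

If $\#A=1$, then $x_n^i$ is itself a root. Otherwise, split $A$ into classes of points at mutual distance $o(\rho_n)$. There are at least two classes. At scale $\rho_n$, all $p_{n,j}$ with $j\in A$ have a common nonzero limit. By the induction hypothesis and Hurwitz's theorem, this limit has a root of multiplicity at least $\#A'$ at the limit point of each class $A'$. A second application of Hurwitz's theorem proves the claim.

{\bf Step 4.} The claim gives $\nu<m$. As the lines $L_n$ were arbitrary, $\nu_r(L)<m$ for all $L$ when $r$ is small.

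Choose $\lambda_n\to0$ realizing the upper limit in \eqref{eq:density}. By Lemma \ref{l:order} we may assume that $u(\lambda_n\cdot)/\|u\|_{0,\lambda_n}\to P_\infty$, a nonzero homogeneous polynomial of degree $k=k(0)$. Fix a line $L$ on which $P_\infty\not\equiv0$, and apply Step 3 with $L_n=L$. By \eqref{eq:adm}, $P_{n,1}(\lambda_n\cdot-x_n^1)/\|u\|_{0,\lambda_n}\to P_\infty$. Therefore $\limsup_n\nu_{\lambda_n}(L)\le\nu_\infty(L)$, where $\nu_\infty(L)$ is the number of roots of $P_\infty$ on $L\cap\overline{B_1}$, with multiplicity.

In almost every two-dimensional subspace, the zeros of $P_\infty$ form at most $k$ lines through the origin, counted with multiplicity. Almost every $L$ lies in exactly one such subspace, and $dL$ is rotation invariant. Hence $\int\nu_\infty\,dL$ is at most $k$ times the same integral for the polynomial $x_1$, which equals $c_N\omega_{N-1}$. We now apply Fatou's lemma in \eqref{eq:crofton}, use \eqref{eq:bad}, and let $\gamma\to0$.
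\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:unif}}
Let $S\subset Z^*$ have mutual distances at least $r_n$. For $x\in S$ let $i(x)$ be the largest $i\in\{1,\dots,n\}$ with $\mu(B_{r_i}(x))>r_i^{1/2}$, and let $i(x)=0$ if there is none. Since $\mu$ has mass at most $1$, the set $\{x\in S:i(x)=i\}$ is covered by at most $Cr_i^{-1/2}$ balls of radius $2r_i$. Proposition \ref{p:count} applies to its intersection with each of them. As $N\ge2$,
\[
\#S\le m^{Cm}r_n^{1-N}\sum_{i=0}^nr_i^{N-3/2}\le\Lambda^{C\Lambda}r_n^{1-N}.
\]
Taking $S$ maximal, we cover $Z^*$ by $\Lambda^{C\Lambda}r_n^{1-N}$ balls of radius $r_n$, for every $n$. This gives both estimates, because $\HH(\Sigma)=0$.\qed

\subsection{Proof of Theorems \ref{t:uc} and \ref{t:struct}}
Every $x_0\in\Omega$ has a radius $R$ with $\overline{B_{64R}(x_0)}\subset\Omega$ and $\|V\|_{L^{N/2s}(B_{64R}(x_0))}\le\e_0$. The function $u(x_0+R\,\cdot)$ solves \eqref{eq:main} in $B_{64}$ with a potential of the same norm. By Lemma \ref{l:order}, either $u\equiv0$ in $B_R(x_0)$, or $u$ has finite vanishing order at every point of this ball. The set of points near which $u$ vanishes is thus open and closed in $\Omega$.

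If $u\not\equiv0$ in $\Omega$, this set is empty, and Sections \ref{s:approx} and \ref{s:count} apply around every $x_0$. Theorem \ref{t:struct}(i) follows from Lemma \ref{l:rect} and Theorem \ref{t:unif}. Part (ii) follows from Lemma \ref{l:order} and Proposition \ref{p:density}. By Theorem \ref{t:unif}, $Z(u)$ has locally finite $\HH$ measure, which proves Theorem \ref{t:uc}.\qed

\subsection{Proof of Theorem \ref{t:sub}}
We build a solution with many zeros near infinity and then apply an inversion. Fix integers $b,d,D$ with
\[
b(N-2st)>N(N+1),\qquad d>bN+2sN+N+2s,\qquad D>d .
\]
Constants may depend on these numbers. Let $0\le\chi\in C_c^\infty(B_1)$ have integral $1$, and let $\chi_\rho=\rho^{-N}\chi(\cdot/\rho)$. Set
\[
g_\rho=\sum_{i=0}^D(-1)^i\binom Di\chi_\rho(\cdot-ie_1),\qquad W_\rho=Ig_\rho .
\]
There are $c,C,\delta>0$ such that, for all small $\rho$:
\begin{itemize}
\item $|W_\rho(x)|\le C|x|^{-D}$ for $|x|\ge2D$, since $W_\rho$ is a difference of order $D$ of $I\chi_\rho$;
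\item $|W_\rho|\ge c\rho^{2s-N}$ on the support of $g_\rho$;
\item $W_\rho\ge2$ on $B_\delta$, and $W_\rho\le-2$ on $B_\delta(e_1)$.
\end{itemize}
The last two facts hold because the nearest bump dominates the others.

Let $h_k=2^{-Nk}$, $\rho_k=2^{-bk}$ and $Y_k=Th_k\mathbb Z^N\cap B_{2^k/8}(2^ke_1)$, where $T\ge4D$. For large $k$, $\#Y_k$ is comparable to $T^{-N}2^{N(N+1)k}$. Define
\[
\tilde f=\sum_{k\ge k_0}\sum_{y\in Y_k}2^{-dk}h_k^{-2s}g_{\rho_k}\Big(\frac{\cdot-y}{h_k}\Big),\qquad
\tilde u=I\tilde f=\sum_{k\ge k_0}\sum_{y\in Y_k}2^{-dk}W_{\rho_k}\Big(\frac{\cdot-y}{h_k}\Big).
\]
Consider the cell $B_{2Dh_k}(y)$, $y\in Y_k$. There, the other terms of $\tilde u$ with the same $k$ add up to at most $C2^{-dk}T^{-D}$. The terms with $k'\ne k$ add up to at most $C2^{-Dk}\sum_{k'}\#Y_{k'}h_{k'}^D\le C2^{-Dk}$. If $T$ and $k_0$ are large, the total is at most $2^{-dk}$.

It follows that $|\tilde f|\le C(\rho_kh_k)^{-2s}|\tilde u|$ in the cell. Moreover $\tilde u$ has opposite signs on $B_{\delta h_k}(y)$ and $B_{\delta h_k}(y+h_ke_1)$, so its zeros in the cell have $\HH$ measure at least $ch_k^{N-1}$.

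By the choice of $d$, the function $f(x)=|x|^{-N-2s}\tilde f(x^*)$ extends to a continuous function with compact support. Hence $u=If$ is continuous and belongs to $\mathcal D^{s,2}(\R^N)$. By \eqref{eq:kelvin}, $u(x)=|x|^{2s-N}\tilde u(x^*)$. Let $V=f/u$ where $f\ne0$, and $V=0$ elsewhere. Then
\[
\int|V|^t=\int_{\{\tilde f\ne0\}}|\tilde f/\tilde u|^t|y|^{4st-2N}dy\le C\sum_k\#Y_k\,(\rho_kh_k)^{N-2st}<\infty .
\]
The inversion scales lengths in the cells of $Y_k$ by a factor comparable to $4^{-k}$. Thus
\[
\HH(Z(u)\cap B_1)\ge c\sum_k\#Y_k\,(4^{-k}h_k)^{N-1}\ge cT^{-N}\sum_k4^k=\infty.\eqno\qed
\]

\subsection{Proof of Theorem \ref{t:nolin}}
The solution will be the sum of an $s$-harmonic function of $x_1$ and of finitely many waves oscillating in $x_2$. Each wave has its source where the first term dominates, and it produces zeros where it dominates in turn. We first arrange the logarithms of the amplitudes.

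A \emph{tent} is a function $T(t)=h-\omega|t-\xi|$ on $\R$, with slope $\omega\ge1$ and apex $\xi\in(-1,1)$. A \emph{configuration} consists of:
\begin{itemize}
\item a monic polynomial $Q$ of degree $d\ge1$ with all roots in $[-1,1]$, for which we write $\varphi=\frac1d\log|Q|$;
\item finitely many tents $T_j$, with heights $h_j$, slopes $\omega_j$ and apexes $\xi_j$;
\item compact intervals $E_j\subset(-1,1)$, one for each tent.
\end{itemize}
We require that, for every $j$,
\begin{equation}\label{eq:conf}
\varphi(\xi_j)>\max\big\{-2,\ \max_iT_i(\xi_j)\big\},\qquad
T_j>\max\big\{-2,\ \varphi,\ \max_{i\ne j}T_i\big\}\ \text{ on }E_j .
\end{equation}
In particular the $E_j$ are disjoint. The \emph{gain} of the configuration is $G=\sum_j\omega_j|E_j|$.

\begin{Lemma}\label{l:tents}
There are configurations with arbitrarily large gain.
\end{Lemma}

\begin{proof}
Let $0<\ell<1/8$. From a configuration with gain $G$ we construct one with gain at least
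\[
\ell+(1-C\ell^{3/2})G,
\]
where $C$ is absolute. The gain then increases by at least $\ell/2$ as long as $G\le(2C\sqrt\ell)^{-1}$. Starting from $Q(t)=t$ with no tents, and taking $\ell$ small, we obtain the lemma.

{\bf Step 1.} We define the new polynomial. The semicircle law $d\sigma=\frac2\pi\sqrt{1-t^2}\,dt$ has logarithmic potential
\[
U(t)=\int\log|t-y|\,d\sigma(y)=t^2-\tfrac12-\log2>-2\qquad\text{on }[-1,1].
\]
For large $M$ define $t_1<\dots<t_M$ by $\sigma([-1,t_i])=(i-\frac12)/M$. These points are at distance at least $1/M$ from each other and at least $1/2M$ from $\pm1$. As $M\to\infty$,
\begin{equation}\label{eq:riemann}
\frac1M\sum_{i:\,|t-t_i|\ge1/2M}\log|t-t_i|\to U(t)\qquad\text{uniformly on }[-1,1].
\end{equation}
Indeed, for the truncated kernel $\log\max\{|t|,\delta\}$ the full sums converge uniformly. By the separation of the points, the truncation causes an error $O(\delta)+o(1)$.

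Let $\rho=M^{-3}$ and $\tilde Q(t)=\prod_i\rho^dQ((t-t_i)/\rho)$. Its normalized logarithm is
\[
\tilde\varphi(t)=\frac1M\sum_i\Big[\varphi\Big(\frac{t-t_i}\rho\Big)+\log\rho\Big].
\]
Where $|t-t_i|\ge1/2M$, the $i$-th bracket equals $\log|t-t_i|+O(M^{-2})$ and has derivative $O(M)$. Elsewhere it is negative. Let $\xi=(t_{M-1}+t_M)/2$, which tends to $1$. By \eqref{eq:riemann},
\begin{equation}\label{eq:macro}
\tilde\varphi\le U+o(1)\quad\text{on }[-1,1],\qquad\tilde\varphi(\xi)=U(\xi)+o(1).
\end{equation}
Moreover, uniformly in $i$ and $|y|\le1$,
\begin{equation}\label{eq:micro}
\tilde\varphi(t_i+\rho y)=c_i+\frac1M\big(\varphi(y)+O(M^{-1})\big),\qquad\text{where }c_i=U(t_i)+o(1).
\end{equation}

{\bf Step 2.} We define the new tents. On $[-1,1]$, the function $U(t)+(t-1+4\ell)(1-\ell-t)$ is affine with slope $2-5\ell\ge1$. Let $T$ be the tent with apex $\xi$ that agrees with it to the left of $\xi$. We attach to $T$ the interval $E=[1-3\ell,1-2\ell]$. For large $M$,
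\begin{equation}\label{eq:T}
T\le U-4\ell^2\ \text{ on }[-1,1-5\ell],\qquad T\ge U+2\ell^2\ \text{ on }E,\qquad T(\xi)\le U(\xi)-\ell^2 .
\end{equation}
For every $i$ with $t_i\le1-5\ell$ and every $j$, we also take the tent and the interval
\[
T_{ij}(t)=c_i+\frac1MT_j\Big(\frac{t-t_i}\rho\Big),\qquad E_{ij}=t_i+\rho E_j .
\]
The slope of $T_{ij}$ is $M^2\omega_j$.

We check \eqref{eq:conf} for large $M$. On $\{|t-t_i|\ge1/2M\}$ the tent $T_{ij}$ tends uniformly to $-\infty$. So it matters only at the apexes and on the intervals with the same index $i$. The inequalities at $\xi$ and on $E$ then follow from \eqref{eq:macro} and \eqref{eq:T}.

At the apex of $T_{ij}$ the value of $\tilde\varphi$ is $U(t_i)+o(1)$, and so are the values of $T_{ij}$ on $E_{ij}$. They exceed $-2$, and they exceed $T$ by \eqref{eq:T}. The inequalities among $\tilde\varphi$ and the tents with the same $i$ follow from \eqref{eq:micro}, because the original inequalities \eqref{eq:conf} hold with a positive margin.

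The tent $T$ contributes at least $\ell$ to the gain, and each index $i$ that we used contributes $G/M$. The proportion of unused indices is at most $\sigma([1-5\ell,1])+1/M\le C\ell^{3/2}$ for large $M$.
\end{proof}

We now fix a configuration with gain $G>0$ and let $n$ be a large multiple of $d$. Lemma \ref{l:runge}, applied to $Q^{n/d}$, gives a function $b$ that is $s$-harmonic in $(-128,128)$. It satisfies $\|b\|_\infty\le e^{Cn}$, and $|b-Q^{n/d}|\le e^{-2n}$ on the complex disc of radius $2$. Recall that $|Q^{n/d}|=e^{n\varphi}$.

Let $0\le\chi\in C_c^\infty(-1,1)$, $\chi\not\equiv0$, and let $a=(1-\partial_t^2)^{-s}\chi$. The Bessel kernel of $(1-\partial_t^2)^{-s}$ is positive, integrable, and asymptotic to $c|t|^{s-1}e^{-|t|}$ at infinity. Hence $a>0$ and
\[
\log a(t)=-|t|+O(\log(2+|t|)),\qquad|a^{(k)}(t)|\le C_k(1+|t|)^se^{-|t|}.
\]
Define
\[
u(x)=b(x_1)+\sum_je^{nh_j}a\big(n\omega_j(x_1-\xi_j)\big)\cos(n\omega_jx_2).
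\]
For $|x_1|\le1$, the amplitude of the $j$-th wave is $\exp(nT_j(x_1)+O(\log n))$. In the slab $|x_1|<128$ we have
\[
(-\Delta)^su=f:=\sum_j(n\omega_j)^{2s}e^{nh_j}\chi\big(n\omega_j(x_1-\xi_j)\big)\cos(n\omega_jx_2).
\]

The function $f$ is supported in the slabs $|x_1-\xi_j|<1/n$. In the $j$-th slab, the first condition in \eqref{eq:conf} gives $|u|\ge c\,e^{n\varphi(\xi_j)}$. There the derivatives of $u$ of any fixed order are at most $e^{n\varphi(\xi_j)}$ times a power of $n$. Those of $f$ obey the same bound with an extra factor $e^{-\delta n}$. Here $c,\delta>0$ depend on the configuration but not on $n$. Therefore $V=f/u$, extended by zero, is smooth and tends to $0$ with all its derivatives as $n\to\infty$.

For $x_1\in E_j$ and large $n$, the second condition in \eqref{eq:conf} shows that the amplitude of the $j$-th wave exceeds the sum of the moduli of all other terms of $u$. So $u$ has the sign of $\cos(n\omega_jx_2)$ wherever this cosine is $\pm1$. Consequently $u$ vanishes at least $2n\omega_j/\pi-2$ times as $x_2$ runs over $(-1,1)$, the other variables being fixed. Integrating in these variables, we find
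\[
\HH(Z(u)\cap B_2)\ge c\,nG\qquad\text{for large }n,
\]
with $c=c(N)$.

Since $h_j<\varphi(\xi_j)\le\log2$, we have $\|u\|_\infty\le e^{Cn}$ for large $n$. The lower bound in the slabs gives $\|u\|_{L^q(B_2)}\ge e^{-3n}$ for large $n$. Thus $u(2\,\cdot)$ is a solution in $B_{64}$ with $\Lambda\le Cn$, where $C$ does not depend on the configuration. We let $G\to\infty$ by Lemma \ref{l:tents}, choosing $n$ large enough for each configuration.\qed

\section{Appendix}

\subsection{Proof of the Carleman inequality}\label{ss:carl}
We prove Proposition \ref{p:carl} by the method of \cite{JK,St}. Fix $\beta$ with $\max\{N-1,2s\}<\beta<N$. For $0\le\Re z\le\beta$ let $I_z$ be the multiplier $|\xi|^{-z}$. Away from the origin its kernel is $c_z|x|^{z-N}$, where
\[
c_z=\pi^{-N/2}2^{-z}\,\Gamma\big(\tfrac{N-z}2\big)/\Gamma\big(\tfrac z2\big)=O(e^{C|z|}).
\]
For bounded $f$ with compact support in $\R^N\setminus\{0\}$, let $T^zf$ be $I_zf$ minus its Taylor polynomial in $\PP$ at the origin. Thus $T^{2s}=T_m$.

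{\bf Step 1.} Let $\Re z=\beta$, $\lambda=(N-z)/2$ and $\alpha=N-\beta\in(0,1)$. Let $r=|x|/|y|$, let $\vartheta\in(0,\pi)$ be the angle between $x$ and $y$, and let $\delta=|r-e^{i\vartheta}|=|x-y|/|y|$. The kernel of $T^z$ is $c_z|y|^{z-N}(F(r)-S(r))$, where
\[
F(w)=(1-we^{i\vartheta})^{-\lambda}(1-we^{-i\vartheta})^{-\lambda}
\]
and $S$ is the Taylor polynomial of $F$ of degree less than $m$. The function $F$ is holomorphic off the two rays $w=(1+\sigma)e^{\pm i\vartheta}$, $\sigma\ge0$, and it decays at infinity. Its jump $[F]$ across the rays is at most $Ce^{C|z|}\sigma^{-\alpha}$. Cauchy's formula gives, with integration over the rays,
\[
F(r)-S(r)=\frac1{2\pi i}\int\frac{[F](w)\,r^m}{w^m(w-r)}\,dw,\qquad
S(r)=\frac1{2\pi i}\int[F](w)\sum_{k<m}\frac{r^k}{w^{k+1}}\,dw .
\]
If $r\le1$, we use the first formula and $|w-r|\ge\max\{\sigma,\delta\}$. If $r>1$, we use the second. The sum in it is bounded by $r^m/\sigma$ and by $2r^m/|w-r|$, hence by $4r^m/(\sigma+\delta)$; also $|F(r)|=\delta^{-\alpha}$. Since $\int_0^\infty\sigma^{-\alpha}(\sigma+\delta)^{-1}d\sigma=C\delta^{-\alpha}$, in both cases
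\[
|F(r)-S(r)|\le Ce^{C|z|}r^m\delta^{-\alpha}.
\]
The kernel is therefore at most $Ce^{C|z|}(|x|/|y|)^m|x-y|^{\beta-N}$. With $q_1=2N/(N-\beta)$, the Hardy--Littlewood--Sobolev inequality gives
\[
\big\||x|^{-m}T^zf\big\|_{q_1}\le Ce^{C|z|}\big\||x|^{-m}f\big\|_{q_1'} .
\]

{\bf Step 2.} Let $\Re z=0$ and $f=g(|x|)Y(x/|x|)$, where $g\in C_c^\infty(0,\infty)$ and $Y$ is a spherical harmonic of degree $l$. Let $\tilde g(w)=\int_0^\infty g(r)r^{-w-1}dr$, an entire function which decays rapidly in vertical strips. The classical formula for the Fourier transform of $|x|^wY$ gives
\[
I_zf=\frac Y{2\pi i}\int_{\Re w=-N/2}M_l(w)\tilde g(w)|x|^{w+z}dw,\qquad
M_l(w)=2^{-z}\frac{\Gamma(\frac{N+l+w}2)\,\Gamma(\frac{l-w-z}2)}{\Gamma(\frac{N+l+w+z}2)\,\Gamma(\frac{l-w}2)} .
\]
We move the contour to $\Re w=m-\frac12$. The poles crossed lie at $w+z=l+2j$, $j\geq0$, and their residues form a polynomial in $\PP$. The new integral is $O(|x|^{m-1/2})$, so it equals $T^zf$.

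On the new line, all four Gamma functions have arguments with real part in $\frac14+\frac12\mathbb Z$. At such points
\[
\Big|\operatorname{Im}\frac{\Gamma'(\zeta)}{\Gamma(\zeta)}\Big|\le\sum_{k\ge0}\frac{|\operatorname{Im}\zeta|}{|\zeta+k|^2}\le C .
\]
Hence $|M_l(w)|\le e^{C|z|}$, uniformly in $l$ and $m$. Plancherel's theorem for the Mellin transform, orthogonality of spherical harmonics, and density give
\[
\big\||x|^{-m-(N-1)/2}T^zf\big\|_2\le e^{C|z|}\big\||x|^{-m-(N-1)/2}f\big\|_2 .
\]

{\bf Step 3.} Apply Stein's interpolation theorem to the analytic family $|x|^{-\tau(z)}T^z|x|^{\tau(z)}$, where $\tau(z)=m+\frac{N-1}2(1-\frac z\beta)$. At $z=2s$ the interpolated exponents are $p$ and $q$. Moreover $\tau(2s)=m-\kappa+N/q$, with
\[
\kappa=\frac12\Big(1-\frac{2s}\beta\Big)+\frac{2s}\beta\cdot\frac{N-\beta}2\in\Big(0,\frac12\Big).
\]
The inequality extends to $f\in L^p$ with compact support in $\R^N\setminus\{0\}$ by density.\qed

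\subsection{Approximation by $s$-harmonic functions}
The following is a quantitative one-dimensional form of the approximation theorem of Dipierro, Savin and Valdinoci \cite{DSV}.

\begin{Lemma}\label{l:runge}
Let $s>0$ be noninteger, and let $Q$ be a monic polynomial of degree $n\ge1$ with all roots in $[-1,1]$. There is a real $b\in C^\infty(\R)$ with $\|b\|_\infty\le e^{Cn}$ and $(-\partial_t^2)^sb=0$ in $(-128,128)$. It extends holomorphically from this interval to the disc of radius $128$, and $|b(t)-Q(t)|\le e^{-2n}$ for complex $|t|\le2$.
\end{Lemma}

\begin{proof}
Let $\sigma=\lceil s\rceil-s\in(0,1)$ and $R\ge128$. For $G\in C_c^\infty(\frac12,1)$ put $g(y)=Ry^{2\sigma-1}G(R/y)$, which is supported in $(R,2R)$. Let $b$ be the constant multiple of $(-\partial_t^2)^\sigma g$ for which, when $|t|<R$,
\[
b(t)=\int(y-t)^{-1-2\sigma}g(y)\,dy=\sum_{k\ge0}\beta_k\Big(\frac tR\Big)^k\int w^kG(w)\,dw,\qquad
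\beta_k=\prod_{j=1}^k\frac{2\sigma+j}j\in[1,3^k].
\]
Then $(-\partial_t^2)^sb$ is a multiple of $(-\partial_t^2)^{\lceil s\rceil}g$, so it vanishes in $(-R,R)$.

Write $Q=\sum q_kt^k$, so that $|q_k|\le2^n$. We prescribe $\int w^kG=R^kq_k/\beta_k$ for $0\le k\le2n$. We look for $G$ as a fixed nonnegative bump function times a polynomial of degree at most $2n$. By \eqref{eq:remez} in one dimension, applied on $[-2,2]$, and Bernstein's bound for polynomials in the complex plane, the Gram matrix of the monomials for this weight has least eigenvalue at least $C^{-n}$. Hence there is a solution with $\|G\|_{C^2}\le(CR)^n$, where $C$ does not depend on $R$. For $|t|\le2$,
\[
|b(t)-Q(t)|\le(CR)^n\sum_{k>2n}(6/R)^k\le(36C/R)^n .
\]
We fix $R$ so large that this is at most $e^{-2n}$. Then $\|b\|_\infty\le C\|g\|_{C^2}\le e^{Cn}$.
\end{proof}

\end{document}
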